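\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Bi-Lipschitz coordinates at the critical exponent]{On bi-Lipschitz coordinates at the critical Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
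We prove that a Reifenberg flat metric space has bi-Lipschitz coordinates if its flatness numbers have a small sum on average along curves. It is enough that on each scale they are small in $\ell^p$, for some finite $p$. As a consequence, graphs of $W^{2,n}$ functions, integral $n$-varifolds satisfying Allard's condition with mean curvature in $L^n$, and non-collapsed manifolds with small curvature in $L^{n/2}$ have bi-Lipschitz coordinates in every dimension. We also show that $e^{nu}$ is comparable to a quasiconformal Jacobian whenever $\nabla u\in L^n(\R^n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$ and let $u$ be a function on $\R^n$ with $\nabla u\in L^n$. Such a function has bounded mean oscillation, but it may be unbounded. Bourgain, Brezis and Mironescu \cite{BBM} discovered that on closed curves it nevertheless behaves like a bounded function. If $u$ is smooth and $\gamma$ is a closed curve of length $|\gamma|$ with unit tangent $\tau$, then
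\begin{equation}\label{circ}
\Big|\int_\gamma u\,\tau\,ds\Big|\leq C|\gamma|\,\|\nabla u\|_{L^n}.
\end{equation}
Estimates of this kind led Van Schaftingen \cite{VS} to a scale of spaces between $W^{1,n}$ and BMO. Butaev \cite{But} introduced their non-homogeneous versions $d^k$, described $d^{n-1}$ by line integrals, and carried the theory to Lipschitz domains and to manifolds with bounded geometry. For the linear theory in other critical spaces see \cite{BRWY,Ars,DDS}.

On a manifold with bounded geometry, good coordinates are given in advance. In this paper we use estimates like \eqref{circ} to \emph{construct} coordinates. The obstacle is the same failing embedding $W^{1,n}\not\subset L^\infty$. If the second fundamental form is in $L^n$, or the curvature is in $L^{n/2}$, then graph coordinates and harmonic coordinates need not be bi-Lipschitz.

In dimension two, better coordinates exist. Toro \cite{T1} and M\"uller and \v Sver\'ak \cite{MS} proved this for surfaces with second fundamental form in $L^2$. Bonk and Lang \cite{BL} treated intrinsic curvature in $L^1$, and Bi and Zhou \cite{BZ} treated varifolds with mean curvature in $L^2$. For $n\geq3$, the results known to us give topological or bi-H\"older conclusions \cite{Rei,CC,CHL}, or they assume more, such as a stronger norm or conformal flatness \cite{T2,MR,BHS2}. We obtain bi-Lipschitz coordinates in all dimensions.

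The link with \eqref{circ} is the following. A $1$-form whose integral over every closed curve is at most $\eps$ times the length is uniformly $\eps$-close to an exact form. If every member of an orthonormal coframe has this property, then the primitives are almost isometric coordinates. We carry out this idea in a metric space $(X,d)$, with closed balls $B(x,r)$. We write $\B_r=\{w\in\R^n:|w|<r\}$.

\begin{definition}
The flatness number of $X$ at $(x,r)$ is
\[
\alpha(x,r)=\inf_{\phi:B(x,r)\to\R^n}\ \sup_{y,z\in B(x,r)}\frac{\big||\phi(y)-\phi(z)|^2-d(y,z)^2\big|}{r^2}.
\]
We call $X$ thick at $(x,r)$ if there is a map $\psi:\overline\B_r\to X$ with $\psi(0)=x$ and $\big|d(\psi(w),\psi(w'))-|w-w'|\big|\leq\delta_nr$. Here $\delta_n$ is a small constant fixed in Section 2.
\end{definition}

Thickness and smallness of $\alpha$ together are a form of Reifenberg flatness.

\begin{definition}
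A chain is a finite sequence $\Gamma=(x_0,\dots,x_m)$ in $X$. Its length is $|\Gamma|=\sum d(x_{i-1},x_i)$. We put
\[
J(\Gamma)=\sum_{r\in2^{\mathbb Z},\ r\leq|\Gamma|}r\,\max_S\sum_{y\in S}\alpha(y,r),
\]
where $S$ runs over the $r$-separated subsets of $\{x_0,\dots,x_m\}$, that is, the subsets whose distinct points are at distance at least $r$.
\end{definition}

\begin{definition}
We say that $X$ has $\Lambda$-coordinates of radius $\rho$ at $o$ if there is a $\Lambda$-bi-Lipschitz map $\Psi:\B_\rho\to X$ with $\Psi(0)=o$ whose image contains $B(o,\rho/3)$.
\end{definition}

If this holds for all $\rho$, then $X$ is $\Lambda$-bi-Lipschitz homeomorphic to $\R^n$, by the Arzel\`a--Ascoli theorem. Section 2 collects preliminary facts. In Section 3 we prove the main result.

\begin{theorem}\label{main}
There are $\eps_n,c,C>0$, depending only on $n$, with the following property. Let $X$ be complete, $o\in X$, $R>0$ and $0<\eps\leq\eps_n$. Assume that
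\begin{enumerate}
\item $X$ is thick at $(x,r)$ and $\alpha(x,r)\leq\eps$ for $x\in B(o,R)$ and $r\leq R$;
\item $J(\Gamma)\leq\eps|\Gamma|$ for every chain in $B(o,R)$ with $|\Gamma|\leq R$.
\end{enumerate}
Then $X$ has $(1+C\eps)$-coordinates of radius $cR$ at $o$.
\end{theorem}

The bi-Lipschitz Reifenberg theorems of Toro \cite{T2}, David and Toro \cite{DT}, and Cheeger and Colding \cite[Appendix 1]{CC} need a sum over all scales to be bounded at every point. When that sum is small, condition (2) follows (Remark \ref{dini}). The next condition involves no sum over scales, and it is the one that scale-invariant energies provide.

\begin{cor}\label{lp}
Let $X$ be complete and thick at $(x,r)$ for $x\in B(o,R)$ and $r\leq R$. Let $1\leq p<\infty$ and $0<4p\eps\leq\eps_n$. Assume that
\[
\sum_{y\in S}\alpha(y,r)^p\leq\eps^p
\]
for every $r\leq R$ and every $r$-separated set $S\subset B(o,R)$. Then $X$ has $(1+Cp\eps)$-coordinates of radius $cR$ at $o$.
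\end{cor}

In Section 4 we consider subsets of Euclidean space, with the Euclidean distance. The case $n=2$ of the following theorem is due to Toro \cite{T1}.

\begin{theorem}\label{graph}
Let $n\geq2$. The graph of every real function $u\in W^{2,n}_{\rm loc}(\R^n)$ is a Lipschitz manifold. If $\|\nabla^2u\|_{L^n(\R^n)}\leq\eps\leq\eps(n)$, then the graph is $(1+C\eps^2)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{theorem}

Allard's theorem \cite{All} gives $C^{1,1-n/p}$ regularity when the mean curvature is in $L^p$ with $p>n$. We prove a bi-Lipschitz version at $p=n$. The case $n=2$ is due to Bi and Zhou \cite{BZ}. Here $\omega_n$ is the volume of $\B_1$.

\begin{theorem}\label{allard}
Let $2\leq n<N$ and $\tau>0$. There is $\delta>0$ with the following property. Let $V$ be an integral $n$-varifold in the open unit ball of $\R^N$, with weight $\mu$, support $\Sigma$ and first variation $-H\mu$. If $0\in\Sigma$, the total mass is at most $(1+\delta)\omega_n$, and $\|H\|_{L^n(\mu)}\leq\delta$, then $\Sigma$ has $(1+\tau)$-coordinates of radius $c(n)$ at $0$.
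\end{theorem}

In Section 5 we turn to Riemannian manifolds, which are always smooth, connected and complete.

\begin{theorem}\label{riem}
Let $n\geq3$ and $v>0$. Let $M$ be a Riemannian $n$-manifold such that $\vol B(x,r)\geq vr^n$ for $x\in B(o,R)$ and $r\leq R$, and
\[
\|\Rm\|_{L^{n/2}(B(o,R))}\leq\eps\leq\eps(n,v).
\]
Then $M$ has $(1+C(n)\eps)$-coordinates of radius $c(n,v)R$ at $o$. If the assumptions hold for all $R$, then $M$ is $(1+C(n)\eps)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{theorem}

Flat cylinders show that the volume bound cannot be dropped. For immersed submanifolds with small second fundamental form it is automatic (Corollary \ref{imm}).

We end with a nonlinear refinement of the embedding $W^{1,n}\subset\mathrm{BMO}$. By a theorem of Reimann \cite{Reim}, $\log\det Df\in\mathrm{BMO}$ for every quasiconformal map $f$.

\begin{theorem}\label{jac}
Let $n\geq2$, $u\in W^{1,n}_{\rm loc}(\R^n)$ and $\nabla u\in L^n(\R^n)$. There is a quasiconformal map $f:\R^n\to\R^n$ with $\log\det Df-nu\in L^\infty$. If $\|\nabla u\|_{L^n}\leq\eps\leq\eps(n)$, then one can take $|Df-e^uI|\leq C\eps e^u$ a.e.
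\end{theorem}

The planar case of the first statement is due to Bonk, Heinonen and Saksman \cite{BHS}.

Several ingredients are borrowed. Coordinates were obtained from frames by H\'elein \cite{Hel} for surfaces, and by Heinonen and Sullivan \cite{HS} for frames with bounded exterior derivative. The cutting of a loop into regular pieces follows Hernandez and Spector \cite{HeS}. Lemma \ref{osc} follows the approach to Allard's theorem in \cite{DGS}. The proof of Theorem \ref{jac} combines the method of quasiconformal flows \cite{BHS,BHS2} with the theorem of Bourgain and Brezis.

\section{Preliminaries}

Unless stated otherwise, $C$ depends only on $n$. Matrices carry the operator norm, and $\osc_D\phi=\sup_{y,z\in D}|\phi(y)-\phi(z)|$.

\subsection{The theorem of Bourgain and Brezis}
The dual form of \eqref{circ} is needed only in Section 5.

\begin{theorem}[{\cite[Theorem 5]{BB}}]\label{BB}
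Let $n\geq2$. For every $1$-form $\varphi$ with coefficients in $W^{1,n}(\R^n)$ there is a $1$-form $\chi$ with $d\chi=d\varphi$ and $\|\chi\|_{L^\infty}\leq C\|d\varphi\|_{L^n}$.
\end{theorem}

\begin{cor}\label{prim}
Let $D$ be $\R^n$ or a ball, and let $\theta$ be a $1$-form with coefficients in $L^\infty\cap W^{1,n}(D)$. There is a Lipschitz function $f$ on $D$ with $\|df-\theta\|_{L^\infty}\leq C\|d\theta\|_{L^n(D)}$.
\end{cor}
\begin{proof}
If $D=\R^n$, put $\varphi=\theta$. Otherwise rescale so that $D=\B_1$. The homotopy operator of \cite{IL} gives $\varphi$ with $d\varphi=d\theta$ on $D$ and $\|\varphi\|_{W^{1,n}}\leq C\|d\theta\|_{L^n}$, and we extend $\varphi$ to $\R^n$. In both cases $\theta-\chi$ is bounded and closed on $D$, so it equals $df$.
\end{proof}

\subsection{Flatness numbers}
For $D\subset X$, the \emph{error} of $\phi:D\to\R^n$ is $\sup_{y,z\in D}\big||\phi(y)-\phi(z)|^2-d(y,z)^2\big|$. The infimum defining $\alpha(x,r)$ is attained, by Tychonoff's theorem. We call the minimizers \emph{optimal}. Restricting an optimal map gives
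\begin{equation}\label{mono}
s^2\alpha(y,s)\leq r^2\alpha(x,r)\quad\text{if }B(y,s)\subset B(x,r).
\end{equation}
For $X\subset\R^N$, Jones' number $\beta(x,r)$ is the infimum over affine $n$-planes $P$ of $r^{-1}\sup_{y\in B(x,r)}\dist(y,P)$. Orthogonal projection onto $P$ and Pythagoras' theorem give
\begin{equation}\label{ab}
\alpha(x,r)\leq4\beta(x,r)^2.
\end{equation}
See \cite{Vio} for related comparisons.

\subsection{Almost isometric maps}

\begin{lem}\label{rigid}
There are $t_n,C>0$ such that the following holds for all sufficiently small $\delta_n$. Let $X$ be thick at $(z,s)$ and let $B(z,2s)\subset D\subset B(z,8s)$. Let $\phi,\phi':D\to\R^n$ have error at most $ts^2$, where $t\leq t_n$. Then
\begin{enumerate}
\item[(a)] $\osc_D(\phi'-M\phi)\leq Cts$ for some $M\in O(n)$;
\item[(b)] $C^{-1}|A|s\leq\osc_D(A\phi)\leq C|A|s$ for every $n\times n$ matrix $A$.
\end{enumerate}
\end{lem}
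\begin{proof}
We may assume $\phi(z)=\phi'(z)=0$, so that $|\phi|,|\phi'|\leq9s$. Let $y_i=\psi(se_i)$, and let $P,P'$ be the matrices with columns $\phi(y_i)/s$ and $\phi'(y_i)/s$. By polarization, $|P^TP-I|\leq C(\delta_n+t)\leq1/2$. This gives (b). Polarization also gives
\[
|\phi'(y)\cdot\phi'(y')-\phi(y)\cdot\phi(y')|\leq3ts^2\quad(y,y'\in D).
\]
Taking $y,y'$ among the $y_i$, we see that $T=P'P^{-1}$ satisfies $|T^TT-I|\leq Ct$. So $|T-M|\leq Ct$ for some $M\in O(n)$. Taking only $y'$ among the $y_i$, we get $|T^T\phi'(y)-\phi(y)|\leq Cts$. This proves (a).
\end{proof}

We fix $\delta_n$ so small that the next lemma also holds.

\begin{lem}\label{onto}
Let $X$ be thick at $(x,r)$, and let $f:B(x,2r)\to\R^n$ be $(1+\delta_n)$-bi-Lipschitz. If $|w-f(x)|\leq r$, then $|w-f(x')|\leq r/2$ for some $x'\in B(x,2r)$.
\end{lem}
\begin{proof}
The map $f\circ\psi$ has error at most $C\delta_nr^2$ on $\overline\B_r$. Compare it with the identity by Lemma \ref{rigid}, applied in $\R^n$ with $s=r/2$. We get $|f(\psi(\xi))-f(x)-M\xi|\leq C\delta_nr\leq r/2$. Take $x'=\psi(M^{-1}(w-f(x)))$.
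\end{proof}

\section{Coordinates on metric spaces}

Assume the hypotheses of Theorem \ref{main}. Let $r_0$ be the power of $2$ with $R/32<r_0\leq R/16$, and let $U=B(o,r_0/8)$. Put $r_k=\lambda^kr_0$, where $\lambda\leq1/16$ is a power of $2$ that depends only on $n$ and is chosen below. The constant $\eps_n$ is chosen after $\lambda$.

Let $N_k$ be a maximal $r_k$-separated subset of $U$. Then $N_0$ is a single point. For $x\in U$ put
\begin{gather*}
N_k(x)=N_k\cap B(x,4r_k),\qquad\alpha_k(x)=\alpha(x,16r_k),\\
\sigma_k(x)=\sum_{j=0}^k2^{j-k}\alpha_j(x)\leq2\eps.
\end{gather*}
An optimal map on $B(x,16r_k)$ sends $N_k(x)$ to an $r_k/2$-separated subset of a ball of radius $5r_k$. Hence $N_k(x)$ has at most $C$ points.

\subsection{Aligned charts}
We first rotate the optimal maps so that neighbours differ almost by translations. This plays the role of an orthonormal coframe.

\begin{lem}\label{align}
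There are optimal maps $\phi_{k,a}:B(a,8r_k)\to\R^n$, for $k\geq0$ and $a\in N_k$, with the following property. For $x\in U$, $a,b\in N_k(x)$ and $c\in N_{k+1}(x)$,
\begin{align}
\osc_{B(x,4r_k)}(\phi_{k,a}-\phi_{k,b})&\leq C\sigma_k(x)r_k,\label{hor}\\
\osc_{B(x,4r_{k+1})}(\phi_{k,a}-\phi_{k+1,c})&\leq C\sigma_k(x)r_k.\label{ver}
\end{align}
\end{lem}
\begin{proof}
Until $\lambda$ is fixed, the constants do not depend on it. Take any optimal map for $k=0$, and suppose that the maps of level $k$ have been chosen. The functions
\[
\zeta_a(y)=\frac{(2r_k-d(y,a))_+}{\sum_{b\in N_k}(2r_k-d(y,b))_+},\qquad a\in N_k,
\]
form a partition of unity on $U$ and are $C/r_k$-Lipschitz. For $c\in N_{k+1}$ put $D_c=B(c,8r_{k+1})$ and $\bar\phi_c=\sum_a\zeta_a(c)\phi_{k,a}$ on $D_c$. Take an optimal map on $D_c$. Among its compositions with elements of $O(n)$, let $\phi_{k+1,c}$ be one that minimizes $\osc_{D_c}(\phi_{k+1,c}-\bar\phi_c)$.

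Fix $x\in U$. Let $\eta_kr_k$ be the maximum of the left side of \eqref{hor} over $a,b\in N_k(x)$. Then $\eta_0=0$. Write $\eta=\eta_k$ and $\alpha=\alpha_k(x)$, and let $\phi$ be optimal on $B(x,16r_k)$.

Let $a\in N_k(x)$ and $c\in N_{k+1}(x)$. By \eqref{mono}, the maps $\phi$, $\phi_{k,a}$ and $\phi_{k+1,c}$ all have error at most $256\alpha r_k^2$. Lemma \ref{rigid}(a) gives $M_a,M'_c\in O(n)$ with
\begin{equation}\label{MM}
\begin{aligned}
\osc_{B(a,8r_k)}(\phi_{k,a}-M_a\phi)&\leq C\alpha r_k,\\
\osc_{D_c}(\phi_{k+1,c}-M'_c\phi)&\leq C\lambda^{-2}\alpha r_{k+1}.
\end{aligned}
\end{equation}
By Lemma \ref{rigid}(b), $|M_a-M_b|\leq C(\eta+\alpha)$ for $a,b\in N_k(x)$.

Every $a$ with $\zeta_a(c)\neq0$ belongs to $N_k(x)$. Put $\bar M_c=\sum_a\zeta_a(c)M_a$. Then $\osc_{D_c}(\bar\phi_c-\bar M_c\phi)\leq C\alpha r_k$, and
\[
I-\bar M_c^T\bar M_c=\frac12\sum_{a,b}\zeta_a(c)\zeta_b(c)(M_a-M_b)^T(M_a-M_b).
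\]
So $|\bar M_c-O_c|\leq C(\eta+\alpha)^2$ for some $O_c\in O(n)$. The map $O_c(M'_c)^{-1}\phi_{k+1,c}$ competes in the definition of $\phi_{k+1,c}$. Therefore
\[
\osc_{D_c}(\phi_{k+1,c}-\bar\phi_c)\leq C(\eta^2+\lambda^{-2}\alpha)r_{k+1}.
\]
By \eqref{MM} and Lemma \ref{rigid}(b),
\begin{equation}\label{MMbar}
|M'_c-\bar M_c|\leq C(\eta^2+\lambda^{-2}\alpha).
\end{equation}

If $c,c'\in N_{k+1}(x)$, then $d(c,c')\leq8\lambda r_k$. Since $\sum_a(\zeta_a(c)-\zeta_a(c'))=0$, we get $|\bar M_c-\bar M_{c'}|\leq C\lambda(\eta+\alpha)$. Together with \eqref{MM} and \eqref{MMbar}, this gives
\[
\eta_{k+1}\leq C_1\big(\lambda\eta_k+\eta_k^2+\lambda^{-2}\alpha_k(x)\big).
\]
Fix $\lambda$ with $C_1\lambda\leq1/4$, and require $2C_1\lambda^{-2}\eps_n\leq\lambda$. By induction, $\eta_k\leq\lambda$ and $\eta_{k+1}\leq\frac12\eta_k+C\alpha_k(x)$. Thus $\eta_k\leq C\sigma_k(x)$, which is \eqref{hor}.

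Finally, \eqref{MMbar} gives $|M'_c-M_a|\leq C\sigma_k(x)$. Now \eqref{ver} follows from \eqref{MM}.
\end{proof}

\subsection{Line integrals}
For $y\in U$ choose $a_k(y)\in N_k$ within distance $r_k$ of $y$. For $y,z\in U$ define
\[
\theta_k(y,z)=\phi_{l,a_l(y)}(z)-\phi_{l,a_l(y)}(y),
\]
where $l$ is the largest integer in $[0,k]$ with $d(y,z)\leq r_l$. This vector is constant for large $k$, and we call its final value $\theta(y,z)$. For $y\neq z$ the final $l$ satisfies $\lambda r_l<d(y,z)\leq r_l$. Hence
\begin{equation}\label{size}
\big||\theta(y,z)|-d(y,z)\big|\leq C\eps\,d(y,z).
\end{equation}
By \eqref{ver},
\begin{equation}\label{step}
|\theta_{k+1}(y,z)-\theta_k(y,z)|\leq C\sigma_k(y)r_k.
\end{equation}
The line integral of $\theta$ along a chain is $\Theta(\Gamma)=\sum_i\theta(x_{i-1},x_i)$. We write $s_i$ for the length of $(x_0,\dots,x_i)$.

\begin{lem}\label{sew}
Let $\Gamma=(x_0,\dots,x_m)$ be a chain in $U$ with $m\geq1$, consecutive points distinct, and
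\begin{equation}\label{arc}
s_{i'}-s_i\leq2d(x_i,x_{i'})\quad\text{for }0\leq i<i'<m.
\end{equation}
Then $|\Theta(\Gamma)-\theta(x_0,x_m)|\leq C_2\eps|\Gamma|$.
\end{lem}
\begin{proof}
Put $L=|\Gamma|$. By \eqref{arc}, $L\leq3\diam U<r_0$. Let $k_0\geq0$ satisfy $r_{k_0+1}\leq L<r_{k_0}$.

Let $I_k$ be the set of indices $i$ such that $s_i$ is the first or the last of the numbers $s_0,\dots,s_m$ in an interval $[lr_k,(l+1)r_k)$, $l\in\mathbb Z$. Then $I_k\subset I_{k+1}$. Put
\[
\Theta_k=\sum\theta_k(x_i,x_{i'}),
\]
where the sum is over consecutive elements $i<i'$ of $I_k$. For large $k$ we have $\Theta_k=\Theta(\Gamma)$. Also $\Theta_{k_0}=\theta_{k_0}(x_0,x_m)$, which is within $C\eps L$ of $\theta(x_0,x_m)$ by \eqref{step}.

We pass from $\Theta_k$ to $\Theta_{k+1}$ in two steps. First we refine $I_k$ to $I_{k+1}$ and keep $\theta_k$. A consecutive pair $i<i'$ of $I_k$ is subdivided only if $s_i$ and $s_{i'}$ lie in the same interval of length $r_k$, and then into at most $2/\lambda$ pairs. By \eqref{hor}, on all these pairs $\theta_k$ agrees with the increment of the single map $\phi_{k,a_k(x_i)}$, up to $C\sigma_k(x_i)r_k$. These increments telescope. Next we replace $\theta_k$ by $\theta_{k+1}$ and use \eqref{step}. The result is
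\begin{equation}\label{diff}
|\Theta_{k+1}-\Theta_k|\leq C\sum_{j=0}^k2^{j-k}E_{j,k},\qquad E_{j,k}=r_k\sum_{i\in I_{k+1}}\alpha(x_i,16r_j).
\end{equation}
It remains to sum over $k\geq k_0$.

If $16r_j>L$, then $j\leq k_0+1$. Since $I_{k+1}$ has at most $4L/r_{k+1}$ elements, $E_{j,k}\leq C\eps L$. These terms contribute at most $C\eps L$ in total.

Now let $r=16r_j\leq L$. By \eqref{arc}, a ball of radius $r$ contains $x_i$ for at most $Cr/r_k$ indices $i\in I_{k+1}$. Select the point $x_i$, $i\in I_{k+1}$, with the largest $\alpha(x_i,r)$, discard all points at distance less than $r$ from it, and repeat. This produces an $r$-separated set $S$ with
\[
E_{j,k}\leq Cr\sum_{y\in S}\alpha(y,r).
\]
Since $\sum_{k\geq j}2^{j-k}=2$, these terms contribute at most $CJ(\Gamma)\leq C\eps L$.
\end{proof}

The following is the analogue of \eqref{circ}.

\begin{prop}\label{loop}
If $\Gamma$ is a chain in $U$ with $x_m=x_0$, then $|\Theta(\Gamma)|\leq2C_2\eps|\Gamma|$.
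\end{prop}
\begin{proof}
We use induction on $m$. Since $\theta(y,y)=0$, we may assume that $m\geq2$ and that consecutive points are distinct. Consider the subchains $\Gamma'=(x_i,\dots,x_{i'})$ with $i<i'$ and $d(x_i,x_{i'})\leq|\Gamma'|/2$. The whole chain is one of them. Choose one with the fewest steps. It has at least two steps, and by minimality it satisfies \eqref{arc}.

Replace $\Gamma'$ by the single step $(x_i,x_{i'})$. The new closed chain has fewer steps, and its length is at most $|\Gamma|-|\Gamma'|/2$. By Lemma \ref{sew}, $\Theta$ has changed by at most $C_2\eps|\Gamma'|$. Now apply the induction hypothesis.
\end{proof}

\subsection{Construction of the coordinates}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\tau=2C_2\eps$. We use the shortest path formula familiar from cyclic monotonicity. For $1\leq\nu\leq n$ and $y\in U$, let
\[
f^\nu(y)=\inf\{\Theta^\nu(\Gamma)+\tau|\Gamma|:\ \Gamma\text{ is a chain in }U\text{ from }o\text{ to }y\},
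\]
where the superscript denotes the $\nu$-th component. Closing up $\Gamma$ by the step $(y,o)$ and using Proposition \ref{loop}, we see that $f^\nu$ is finite and $f^\nu(o)=0$. Adding one step to a chain gives
\[
f^\nu(z)-f^\nu(y)\leq\theta^\nu(y,z)+\tau d(y,z).
\]
The same holds with $y$ and $z$ exchanged, and Proposition \ref{loop} gives $|\theta(y,z)+\theta(z,y)|\leq2\tau d(y,z)$. Hence $f=(f^1,\dots,f^n)$ satisfies
\[
|f(z)-f(y)-\theta(y,z)|\leq3\sqrt n\,\tau\,d(y,z).
\]
By \eqref{size}, $f:U\to\R^n$ is $(1+C\eps)$-bi-Lipschitz.

Let $\rho=r_0/64$ and $|w|<\rho$. Starting from $y_0=o$, Lemma \ref{onto} produces points $y_j$ with
\[
|w-f(y_j)|\leq2^{-j}\rho,\qquad d(y_j,y_{j+1})\leq2^{1-j}\rho.
\]
All the balls used lie in $B(o,4\rho)\subset U$. By completeness $w\in f(U)$. So $f^{-1}$ is defined on $\B_\rho$, and its image contains $B(o,\rho/3)$.
\end{proof}

\subsection{Sufficient conditions and an example}

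\begin{proof}[Proof of Corollary \ref{lp}]
Taking for $S$ a single point gives $\alpha\leq\eps$. Let $\Gamma$ have length $L$, and let $r\leq L$. An $r$-separated set of points of $\Gamma$ has at most $2L/r$ elements. By H\"older's inequality,
\[
J(\Gamma)\leq\sum_{r\in2^{\mathbb Z},\ r\leq L}r\,\eps\,(2L/r)^{1-1/p}\leq\frac{2\eps L}{1-2^{-1/p}}\leq4p\eps L.\qedhere
\]
\end{proof}

\begin{remark}\label{dini}
For $s\in[0,|\Gamma|]$, let $\gamma(s)$ be a point $x_i$ with $s_i$ nearest to $s$. If $|s-s_i|<r/2$, then $\alpha(x_i,r)\leq4\alpha(\gamma(s),2r)$ by \eqref{mono}. For the points of an $r$-separated set these ranges of $s$ are disjoint. Therefore
\[
J(\Gamma)\leq8\int_0^{|\Gamma|}\sum_{r\in2^{\mathbb Z},\ r\leq|\Gamma|}\alpha(\gamma(s),2r)\,ds.
\]
So the sums $\sum_r\alpha(x,r)$, or $\sum_r\beta(x,r)^2$ for subsets of $\R^N$, need to be small only on average along chains.
\end{remark}

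\begin{example}
The exponent $p=\infty$ is not allowed in Corollary \ref{lp}, and $\alpha$ cannot be replaced by $\alpha^q$ with $q>1$ in the definition of $J$. Let $\ell(t)=(\log(e+1/t))^\eps$ with $\eps$ small. Give $\R$ the metric $|s-s'|\,\ell(|s-s'|)$, and let $X$ be its $\ell^2$ product with $\R^{n-1}$. If $t\ell(t)=r\leq1$, the map $(s,y)\mapsto(\ell(t)s,y)$ shows that $X$ is thick at $(x,r)$ and that $\alpha(x,r)\leq C\eps/\log(e+1/r)$. But the balls of $X$ have Lebesgue measure $o(r^n)$ as $r\to0$. So every nonempty open subset of $X$ has infinite $n$-dimensional Hausdorff measure.
\end{example}

\section{Coordinates on subsets of $\R^N$}

\subsection{Graphs}
For $n\geq3$, the function $|x|(\log(1/|x|))^{-1/2}$ is in $W^{2,n}$ near the origin, while $\sum_k\beta(0,2^{-k})^2=\infty$ for its graph. So Theorem \ref{graph} does not follow from the pointwise criteria.

\begin{proof}[Proof of Theorem \ref{graph}]
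Let $X$ be the graph, and assume $\|\nabla^2u\|_{L^n}\leq\eps$. Fix $r>0$ and tile $\R^n$ by cubes $Q$ of side $r$. Put $e_Q=\|\nabla^2u\|_{L^n(5Q)}$. By the Sobolev inequality there is an affine function $\ell_Q$ with $|u-\ell_Q|\leq Cre_Q$ on $5Q$. Let $P_Q$ be its graph, and let $m_Q=(1+|\nabla\ell_Q|^2)^{1/2}$.

Let $z\in X$ lie over $Q$. Vertical projection from $P_Q$ to $X$ moves points over $5Q$ by at most $C\eps r$. So $X$ is thick at $(z,r)$. The orthogonal distance to $P_Q$ is $|u-\ell_Q|/m_Q$, so $\beta(z,r)\leq Ce_Q/m_Q$.

The part of $X$ over $Q$ lies in a box with one side $Cm_Qr$ and all other sides $Cr$. It therefore contains at most $Cm_Q$ points of an $r$-separated set $S$. By \eqref{ab},
\[
\sum_{z\in S}\alpha(z,r)^{n/2}\leq C\sum_Qm_Q^{1-n}e_Q^n\leq C\eps^n.
\]
Corollary \ref{lp}, with $p=n/2$ and every $R$, gives the second statement.

For the first statement, let $B$ be a small ball and let $\chi$ be a standard cut-off function between $B$ and $2B$. For a suitable affine $\ell$, the function $\ell+\chi(u-\ell)$ equals $u$ on $B$. The $L^n$ norm of its Hessian is at most $C\|\nabla^2u\|_{L^n(2B)}$, which is small.
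\end{proof}

\subsection{Varifolds}
In this subsection constants depend on $n$ and $N$, the sets $B(x,r)$ are balls of $\R^N$, and $V$ is as in Theorem \ref{allard}. The numbers $\beta$ refer to $\Sigma$. The quantity $h(x,r)=\|H\|_{L^n(B(x,r),\mu)}$ is scale invariant. We use two facts from \cite{All}.
\begin{enumerate}
\item[(A)] A sequence of integral $n$-varifolds with locally bounded mass and $\|H\|_{L^n}\to0$ subconverges to a stationary integral varifold \cite[6.4]{All}. The supports converge too, by the lower mass bound \cite[8.3]{All}.
\item[(B)] There is $t_0>0$ with the following property. Suppose that a stationary integral $n$-varifold in $\R^N$ has $0$ in its support and mass at most $(1+t_0)\omega_nr^n$ in $B(0,r)$ for all large $r$. Then it is a plane with multiplicity one. This is the regularity theorem \cite[\S8]{All} on large balls.
\end{enumerate}

\begin{lem}\label{blow}
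Let $V_j$ satisfy the assumptions of Theorem \ref{allard} with $\delta_j\to0$. Let $x_j\in\Sigma_j\cap B(0,1/4)$ and $0<r_j\leq1/4$. The images of $V_j$ under $y\mapsto(y-x_j)/r_j$ subconverge in $\{|y|<2\}$, with their supports, to a plane through $0$ with multiplicity one.
\end{lem}
\begin{proof}
A subsequence of $V_j$ converges to a stationary integral varifold of mass at most $\omega_n$ with $0$ in its support. By the monotonicity formula it is a cone of density one, and by (B) it is a plane. This settles the case $\inf r_j>0$.

We claim that, for large $j$, $\mu_j(B(x_j,r))<(1+t_0)\omega_nr^n$ for all $r\leq1/4$. Otherwise let $\rho_j$ be the largest radius for which this fails. By the first paragraph, $\rho_j\to0$. After rescaling by $\rho_j$, the limit satisfies the assumptions of (B) and has mass at least $(1+t_0)\omega_n$ in $B(0,1)$. This is impossible.

If $r_j\to0$, the claim allows us to apply (A) and (B) to the rescaled varifolds.
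\end{proof}

Hence, given $t>0$, the following holds for small $\delta$. For $x\in\Sigma\cap B(0,1/4)$ and $r\leq1/4$, the set $\Sigma$ is thick at $(x,r)$, and
\begin{equation}\label{flat}
\beta(x,r)\leq t,\qquad\big|\mu(B(x,r))-\omega_nr^n\big|\leq t\omega_nr^n.
\end{equation}

\begin{lem}\label{osc}
There is $\kappa_0\in(0,1/4)$ such that, for small $\delta$, for $x\in\Sigma$ with $B(x,r)\subset B(0,1/4)$, and for every unit vector $e$,
\[
\osc_{\Sigma\cap B(x,\kappa_0r)}(y\cdot e)\leq\tfrac12\osc_{\Sigma\cap B(x,r)}(y\cdot e)+Cr\,h(x,r)^{1/2}.
\]
\end{lem}
\begin{proof}
Rescale so that $x=0$ and $r=1$. Let $h\in(0,1/4)$ be an upper bound for $h(0,1)$, and let $\omega$ be the oscillation of $y\cdot e$ on $\Sigma\cap B(0,1)$. There are affine functions $g_\pm$ with gradients $\pm e$ that are non-negative on this set and satisfy $g_++g_-=\omega$.

Let $g$ be one of them and let $y\in\Sigma\cap B(0,\kappa_0)$. Put $F(\rho)=\rho^{-n}\int_{B(y,\rho)}g\,d\mu$ for $\rho\leq1/2$. The weighted monotonicity formula \cite[18.1]{Sim} gives, in the sense of distributions,
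\[
F'(\rho)\geq\rho^{-n-1}\int_{B(y,\rho)}(z-y)\cdot(\nabla^Vg+gH)\,d\mu(z),
\]
where $\nabla^V$ is the tangential gradient. Testing the first variation with $\frac12(\rho^2-|z-y|^2)_+e$ gives
\[
\Big|\int_{B(y,\rho)}(z-y)\cdot\nabla^Vg\,d\mu\Big|\leq\rho^2\int_{B(y,\rho)}|H|\,d\mu.
\]
By \eqref{flat} and H\"older's inequality, the last integral is at most $Ch\rho^{n-1}$. Since $g\leq2$, we get $F'(\rho)\geq-Ch/\rho$.

Integrate from $s=h^{1/2}$ to $1/2$, and use $F(s)\geq(1-t)\omega_n(g(y)-s)$. This gives
\[
(1-t)\omega_ng(y)\leq2^n\int_{B(0,1/2+\kappa_0)}g\,d\mu+Ch^{1/2}.
\]
Add this inequality for $g_+$ at $y$ and for $g_-$ at another point $y'$ of $\Sigma\cap B(0,\kappa_0)$. By \eqref{flat},
\[
\omega+(y-y')\cdot e\leq\frac{1+t}{1-t}(1+2\kappa_0)^n\omega+Ch^{1/2}.
\]
Choose $t$ and $\kappa_0$ so that the coefficient of $\omega$ on the right is at most $3/2$.
\end{proof}

\begin{lem}\label{improve}
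There is $\kappa\in(0,1/4)$ such that, for small $\delta$, for $x\in\Sigma\cap B(0,1/8)$ and $r\leq1/8$,
\[
\beta(x,\kappa r)\leq\tfrac12\beta(x,r)+Ch(x,r)^{1/2}.
\]
\end{lem}
\begin{proof}
The value of $\kappa$ is specified at the end. Suppose that the inequality fails with $C=j$ for varifolds $V_j$ with $\delta_j\to0$. Rescale so that $x=0$ and $r=1$, and write $\beta_j$ and $h_j$ for $\beta(0,1)$ and $h(0,1)$. Since $\beta(0,\kappa)\leq\beta_j/\kappa$, we have $\beta_j>0$ and $h_j^{1/2}/\beta_j\to0$. By \eqref{flat}, $\beta_j\to0$.

Write $y=(y',y'')\in\R^n\times\R^{N-n}$. After rotations, $|y''|\leq2\beta_j$ on $\Sigma_j\cap B(0,1)$. By Lemma \ref{blow}, a subsequence of $V_j$ converges to $\R^n\times\{0\}$ with multiplicity one. Iterating Lemma \ref{osc} gives $\vartheta>0$ with
\[
|y''-z''|\leq C\beta_j|y-z|^\vartheta+Ch_j^{1/2}\quad\text{for }y,z\in\Sigma_j\cap B(0,1/2).
\]
So there is a continuous function $w$ on $\{|y'|\leq1/3\}$, with $w(0)=0$ and $|w|\leq2$, such that along a subsequence
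\[
\sup\{|y''/\beta_j-w(y')|:\ y\in\Sigma_j\cap B(0,1),\ |y'|\leq1/3\}\to0.
\]

Let $\varphi=\varphi(y')$ be smooth and supported in $\{|y'|<1/3\}$, and let $e\in\{0\}\times\R^{N-n}$. The divergence of the field $(y\cdot e)\nabla\varphi-\varphi e$ along any $n$-plane $T$ equals $(y\cdot e)\tr_T\nabla^2\varphi$. Hence
\[
\Big|\int_{B(0,1)}(y\cdot e)\tr_T\nabla^2\varphi\,dV_j\Big|\leq C_{\varphi,e}h_j.
\]
Dividing by $\beta_j$ and passing to the limit, we find that $w$ is harmonic. Thus $|w(y')-Dw(0)y'|\leq C_3|y'|^2$ for $|y'|\leq1/4$, where $C_3$ does not depend on $\kappa$. It follows that $\beta(0,\kappa)\leq(C_3\kappa+o(1))\beta_j$. This is a contradiction if $C_3\kappa<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allard}]
Put $\rho_k=\kappa^k/8$. Every $\rho_{k+1}$-separated subset of $\R^N$ is a union of at most $(3/\kappa)^N$ sets that are $\rho_k$-separated. Fix $p\geq2n$ with $(3/\kappa)^{N/p}\leq3/2$. Let
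\[
b_k=\sup_S\Big(\sum_{y\in S}\beta(y,\rho_k)^p\Big)^{1/p},
\]
where $S$ runs over the $\rho_k$-separated subsets of $\Sigma\cap B(0,1/8)$. For such $S$ the balls $B(y,\rho_k)$ have bounded overlap, so $\sum_{y\in S}h(y,\rho_k)^{p/2}\leq C\delta^{p/2}$. By Lemma \ref{improve},
\[
b_{k+1}\leq\tfrac32\big(\tfrac12b_k+C\delta^{1/2}\big).
\]
By \eqref{flat}, $b_0\leq Ct$. Hence $b_k\leq C(t+\delta^{1/2})$ for all $k$.

The same bound, with a larger $C$, holds for all radii $r\leq1/8$. By \eqref{ab}, Corollary \ref{lp} applies to $X=\Sigma\cap B(0,1/2)$ with $R=1/8$ and $\eps=C(t^2+\delta)$. This number tends to $0$ with $\delta$.
\end{proof}

\section{Coordinates on Riemannian manifolds}

\subsection{Smooth charts}
For $\Lambda\leq2$, a \emph{$\Lambda$-chart of radius $\rho$ at $x$} is a diffeomorphism $\Psi$ from $\B_\rho$ onto an open subset of $M$, with $\Psi(0)=x$ and $\Lambda^{-1}|\xi|\leq|d\Psi(\xi)|\leq\Lambda|\xi|$. Let $\varrho(x)\in(0,\infty]$ be the supremum of the radii of $2$-charts at $x$. The function $\varrho$ is bounded below on compact sets.

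We use two elementary facts.
\begin{enumerate}
\item[(C)] The image of a $\Lambda$-chart of radius $\rho$ lies in $B(x,2\rho)$ and contains the open ball of radius $\rho/2$. The restriction of the chart to $\B_{\rho/10}$ gives $\Lambda$-coordinates. Both statements follow by comparing lengths of paths.
\item[(D)] Let $F$ be a smooth map from the open ball of radius $\rho$ about $x$ to $\R^n$, with $\Lambda^{-1}|\xi|\leq|dF(\xi)|\leq\Lambda|\xi|$. Lifting the segments that start at $F(x)$ gives a $\Lambda$-chart of radius $\rho/\Lambda$ at $x$.
\end{enumerate}

\begin{lem}\label{smooth}
If $f:B(x,20)\to\R^n$ is $(1+\tau)$-bi-Lipschitz and $0<\tau\leq\tau(n)$, then $\varrho(x)\geq5$.
\end{lem}
\begin{proof}
Let $\chi\geq0$ be a smooth function on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1)$. Let $F(y)$ be the average of $f$ with the weight $\chi(d(y,\cdot)/s)$. For small $s$, this map is smooth on $B(x,10)$.

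Use normal coordinates at $y\in B(x,10)$. By Lemma \ref{rigid}, for small $s$ the map $f$ is within $C\tau s$ of a Euclidean isometry $A$ on $B(y,2s)$. The average of $f-A$ has derivative at most $C\tau$ at $y$. The average of $A$ has derivative $dA+o(1)$ as $s\to0$, uniformly in $y$. So $dF$ is within $C\tau$ of an isometry, and (D) applies.
\end{proof}

We need Uhlenbeck's theorem \cite[Theorem 2.1]{Uhl}, combined with the embedding $W^{1,n/2}\subset L^n$. Let $n\geq3$, and consider a smooth metric connection on a Euclidean vector bundle of rank $n$ over $\overline\B_1$. If its curvature $\Omega$ is small in $L^{n/2}$, then there is an orthonormal frame of class $C^0\cap W^{1,n}$ whose connection form satisfies $\|A\|_{L^n}\leq C\|\Omega\|_{L^{n/2}}$.

\begin{lem}\label{gauge}
Suppose that $\rho<\varrho(x)$ and $\|\Rm\|_{L^{n/2}(B(x,2\rho))}\leq e$, where $0<e\leq e(n)$. Then $M$ has $(1+Ce)$-coordinates of radius $\rho/100$ at $x$.
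\end{lem}
\begin{proof}
Work in a $2$-chart of radius $\rho$. Apply Uhlenbeck's theorem to the Levi-Civita connection on $\overline\B_{\rho/2}$; all the norms involved are scale invariant. We obtain a continuous orthonormal coframe $\theta^1,\dots,\theta^n$ with $d\theta^i=-\sum_jA^i_j\wedge\theta^j$. Hence $\|d\theta^i\|_{L^n}\leq Ce$.

Corollary \ref{prim} gives Lipschitz functions $f^i$ with $|df^i-\theta^i|\leq Ce$. Since $\theta^i$ is continuous, a mollification of $f^i$ satisfies the same estimate on $\B_{\rho/3}$, with a larger $C$. The image of $\B_{\rho/3}$ contains the open ball of radius $\rho/6$ about $x$. By (D) there is a $(1+Ce)$-chart of radius $\rho/10$, and (C) completes the proof.
\end{proof}

In particular, if $300r<\varrho(x)$ and the norm below is small, then $M$ is thick at $(x,r)$ and
\begin{equation}\label{aRm}
\alpha(x,r)\leq C\|\Rm\|_{L^{n/2}(B(x,600r))}.
\end{equation}

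\subsection{Curvature in $L^{n/2}$}

\begin{lem}\label{grow}
There is $K=K(n,v)\geq1$ with the following property. Suppose that $\varrho\geq1/2$ on $B(x,K)$, that $\vol B(x,r)\geq vr^n$ for $r\leq K$, and that $\|\Rm\|_{L^{n/2}(B(x,K))}\leq1/K$. Then $\varrho(x)\geq5$.
\end{lem}
\begin{proof}
Suppose that $(M_j,x_j)$ is a counterexample with $K=j$. By Lemma \ref{gauge}, $M_j$ has $(1+C/j)$-coordinates of a fixed radius at every point of $B(x_j,j-1)$. So a subsequence converges in the pointed Gromov--Hausdorff sense to a complete length space $M_\infty$ that is locally isometric to $\R^n$. Thus $M_\infty=\R^n/G$, where $G$ is a discrete group of isometries acting freely.

Fix a small $r_*=r_*(n)$. The volume bound gives at least $c\,vr^n$ points in $B(x_j,r)$ that are $r_*$-separated. This passes to the limit, so $M_\infty$ has Euclidean volume growth. Therefore $G$ is finite. A finite group of isometries of $\R^n$ has a fixed point, so $G$ is trivial and $M_\infty=\R^n$.

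Fix $R$, and let $S\subset B(x_j,R)$ be $r$-separated. If $r\leq r_*$, the balls $B(y,600r)$, $y\in S$, have bounded overlap. By \eqref{aRm},
\[
\sum_{y\in S}\alpha(y,r)^{n/2}\leq Cj^{-n/2}.
\]
If $r_*\leq r\leq R$, then $S$ has at most $C(R)$ points, and $\alpha(y,r)\to0$ uniformly because $M_j\to\R^n$. In both ranges $M_j$ is thick for large $j$.

By Corollary \ref{lp}, $M_j$ has $(1+o(1))$-coordinates of radius $cR$ at $x_j$. Take $cR=60$ and apply Lemma \ref{smooth}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{riem}]
Let $0<\eps\leq\min(1/K,e(n))$. We claim that $\varrho(o)\geq R/(4K)$.

Suppose not, and put $y_0=o$. As long as there is $y\in B(y_i,K\varrho(y_i))$ with $\varrho(y)<\varrho(y_i)/2$, put $y_{i+1}=y$. All these balls lie in $B(o,R/2)$, where $\varrho$ is bounded below. So the process stops at some $y_i$. After rescaling so that $\varrho(y_i)=1$, we contradict Lemma \ref{grow}.

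Now apply Lemma \ref{gauge} at $o$ with $\rho=R/(8K)$.
\end{proof}

\begin{cor}\label{imm}
Let $n\geq3$, and let $M$ be a complete $n$-manifold isometrically immersed in a Euclidean space. If its second fundamental form has $L^n$ norm at most $\eps\leq\eps(n)$, then $M$ is $(1+C\eps^2)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{cor}
\begin{proof}
The Gauss equation gives $\|\Rm\|_{L^{n/2}}\leq C\eps^2$. The mean curvature term in the Michael--Simon inequality \cite{MiS} can be absorbed by H\"older's inequality. The resulting isoperimetric inequality gives $\vol B(x,r)\geq c(n)r^n$ for all $x$ and $r$. Apply Theorem \ref{riem}.
\end{proof}

\subsection{Conformal metrics}
For smooth $u$, the estimate in Theorem \ref{jac} says that $f$ is an almost isometric coordinate system for the metric $e^{2u}|dx|^2$.

\begin{proof}[Proof of Theorem \ref{jac}]
Let $w$ be Lipschitz with compact support. Corollary \ref{prim}, applied to the forms $w\,dx^i$, gives a Lipschitz map $Y:\R^n\to\R^n$ with
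\begin{equation}\label{field}
|DY-wI|\leq C_4\|\nabla w\|_{L^n}\quad\text{a.e.}
\end{equation}

First let $u\in C_c^\infty(\R^n)$ with $\|\nabla u\|_{L^n}\leq\eps$, where $e^{4C_4\eps}\leq4/3$. Let $m>2\|u\|_{L^\infty}+1$ be an integer. We construct bi-Lipschitz homeomorphisms $f_0=\mathrm{id},f_1,\dots,f_m$ of $\R^n$ such that
\[
Df_j=(1+u/m)^jE_j,\qquad|E_j-I|\leq(1+4C_4\eps/m)^j-1\leq1/3.
\]

Given $f_j$, put $w=u\circ f_j^{-1}$. In the change of variables for $\int|\nabla w|^n$ the scalar factor $(1+u/m)^j$ cancels. Since $|E_j||E_j^{-1}|\leq2$, we get $\|\nabla w\|_{L^n}\leq2\eps$. Take $Y$ as in \eqref{field}. Its Lipschitz constant is less than $m$, so $f_{j+1}=(\mathrm{id}+Y/m)\circ f_j$ is a bi-Lipschitz homeomorphism. With $Z=(DY-wI)\circ f_j$,
\[
E_{j+1}=\Big(I+\frac{Z}{m+u}\Big)E_j,\qquad\Big|\frac{Z}{m+u}\Big|\leq\frac{4C_4\eps}{m}.
\]
This completes the induction. For large $m$, the map $f=f_m$ satisfies $|Df-e^uI|\leq C\eps e^u$.

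Next let $u$ be any function with $\|\nabla u\|_{L^n}\leq\eps$, where $\eps$ is small. Choose $u_i\in C_c^\infty$ and constants $c_i$ such that $\nabla u_i\to\nabla u$ in $L^n$ and $u_i+c_i\to u$ in $L^n_{\rm loc}$. By Trudinger's inequality, $e^{u_i+c_i}\to e^u$ in $L^{2n}_{\rm loc}$. Multiply the map constructed for $u_i$ by $e^{c_i}$, and normalize it to fix the origin. These maps are uniformly quasiconformal and bounded in $W^{1,2n}_{\rm loc}$.

A subsequence converges weakly and locally uniformly to a map $f$. The inequality $|Df-e^uI|\leq C\eps e^u$ is convex in $Df$, so it passes to the limit. In particular $f$ is not constant, and hence it is quasiconformal.

In general, choose $u_0\in C_c^\infty$ with $\|\nabla(u-u_0)\|_{L^n}$ small, and take the map $f$ that corresponds to $u-u_0$. Then $\log\det Df-nu$ is bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

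\bibitem{Ars} D.~Ars\'enio, \emph{The trace-free Beurling--Ahlfors transform and the Bourgain--Brezis problem for Hodge systems}, arXiv:2608.04237.

\bibitem{BZ} Y.~Bi and J.~Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, preprint, 2022.

\bibitem{BHS} M.~Bonk, J.~Heinonen and E.~Saksman, \emph{The quasiconformal Jacobian problem}, Contemp. Math. \textbf{355} (2004), 77--96.

\bibitem{BHS2} M.~Bonk, J.~Heinonen and E.~Saksman, \emph{Logarithmic potentials, quasiconformal flows, and $Q$-curvature}, Duke Math. J. \textbf{142} (2008), 197--239.

\bibitem{BL} M.~Bonk and U.~Lang, \emph{Bi-Lipschitz parameterization of surfaces}, Math. Ann. \textbf{327} (2003), 135--169.

\bibitem{BB} J.~Bourgain and H.~Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. \textbf{9} (2007), 277--315.

\bibitem{BBM} J.~Bourgain, H.~Brezis and P.~Mironescu, \emph{$H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{99} (2004), 1--115.

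\bibitem{BRWY} P.~Bousquet, E.~Russ, Y.~Wang and P.-L. Yung, \emph{Approximation in higher-order Sobolev spaces and Hodge systems}, J. Funct. Anal. \textbf{276} (2019), 1430--1478.

\bibitem{But} A.~Butaev, \emph{On some refinements of the embedding of critical Sobolev spaces into BMO}, arXiv preprint, 2017.

\bibitem{CHL} P.-Y. Chan, S.~Huang and M.-C. Lee, \emph{Manifolds with small curvature concentration}, Ann. PDE \textbf{10} (2024).

\bibitem{CC} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem{DDS} X.~Dai, W.~Deng, Y.~Shi, T.~Wu and Y.~Yang, \emph{Bounded representatives in critical Sobolev--Hodge spaces}, arXiv:2608.07845.

\bibitem{DT} G.~David and T.~Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. \textbf{215} (2012), no.~1012.

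\bibitem{DGS} G.~De~Philippis, C.~Gasparetto and F.~Schulze, \emph{A short proof of Allard's and Brakke's regularity theorems}, Int. Math. Res. Not. (2024).

\bibitem{HS} J.~Heinonen and D.~Sullivan, \emph{On the locally branched Euclidean metric gauge}, Duke Math. J. \textbf{114} (2002), 15--41.

\bibitem{Hel} F.~H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

\bibitem{HeS} F.~Hernandez and D.~Spector, \emph{Fractional integration and optimal estimates for elliptic systems}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem{IL} T.~Iwaniec and A.~Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem{MR} D.~Martino and T.~Rivi\`ere, \emph{Construction of harmonic coordinates for weak immersions}, preprint, 2025.

\bibitem{MiS} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

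\bibitem{MS} S.~M\"uller and V.~\v Sver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. \textbf{42} (1995), 229--258.

\bibitem{Rei} E.~R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. \textbf{104} (1960), 1--92.

\bibitem{Reim} H.~M. Reimann, \emph{Functions of bounded mean oscillation and quasiconformal mappings}, Comment. Math. Helv. \textbf{49} (1974), 260--276.

\bibitem{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, Canberra, 1983.

\bibitem{T1} T.~Toro, \emph{Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds}, J. Differential Geom. \textbf{39} (1994), 65--101.

\bibitem{T2} T.~Toro, \emph{Geometric conditions and existence of bi-Lipschitz parameterizations}, Duke Math. J. \textbf{77} (1995), 193--227.

\bibitem{Uhl} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

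\bibitem{VS} J.~Van~Schaftingen, \emph{Function spaces between BMO and critical Sobolev spaces}, J. Funct. Anal. \textbf{236} (2006), 490--516.

\bibitem{Vio} I.~Y. Violo, \emph{A remark on two notions of flatness for sets in the Euclidean space}, J. Reine Angew. Math. \textbf{791} (2022).

\end{thebibliography}

\end{document}
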